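# The sharp Khinchin inequality for all real exponents $p>q\ge 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best constant in the $L_p$–$L_q$ Khinchin inequality is the Gaussian one for all real $p>q\ge2$. In this range it was known only when $q\in\{2,4\}$ or when both exponents are even. The inequality holds for all random variables of Newman's type $\mathscr L$, so it also covers Steinhaus and spherical sums and Ising ferromagnets. We also find two exact thresholds below $q=2$. The $L_p$–$L_1$ constant is Gaussian if and only if $p\ge5$. For $p\ge6$, the $L_p$–$L_q$ constant is Gaussian if and only if $q\ge1$.

## 1. Introduction

Let $\varepsilon_1,\varepsilon_2,\dots$ be independent symmetric signs, let $G$ be a standard Gaussian variable, and put $\gamma_p=\|G\|_p$. For $0<q<p$, let $C_{p,q}$ be the least constant such that
$$\|S\|_p\le C_{p,q}\|S\|_q$$
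for all finite sums $S=\sum a_j\varepsilon_j$ with real coefficients. The central limit theorem gives $C_{p,q}\ge\gamma_p/\gamma_q$.

### Previous results

A fuller history is given in [1].

* Following Szarek's theorem $C_{2,1}=\sqrt2$ [9], Haagerup [4] found $C_{p,q}$ when one exponent equals 2. His results give $C_{p,q}=\gamma_p/\gamma_q$ for $1.847\ldots\le q\le2\le p$.
* Nayar and Oleszkiewicz [8] proved $C_{p,q}=\gamma_p/\gamma_q$ for even integers $p,q$.
* Barański, Murawski, Nayar and Oleszkiewicz [1] proved it for $q=4$ and all real $p>4$. Gao and Qian [2] then found the $L_p$–$L_4$ constant for a fixed number of summands when $p\ge5$.
* Tang and Tkocz [10] proved $\mathbb E|S|^3\le2\,\mathbb E|S|\,\mathbb ES^2$. Together with Szarek's theorem, this gives $C_{3,1}=2^{2/3}$.

To our knowledge, even $C_{4,3}$ and $C_{7,6}$ were unknown.

A real random variable $X$ is of *type $\mathscr L$* [7] if $M(z)=\mathbb Ee^{zX}$ is even, satisfies $|M(z)|\le Ce^{C'|z|^2}$ on $\mathbb C$, and has only purely imaginary zeros. Random signs are of type $\mathscr L$, and the class is closed under scaling and independent sums.

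Havrilla, Nayar and Tkocz [5] used the Hadamard factorisation of $M$ to compare the even moments of such variables. Their result for other moments compares $L_p$, $p\ge3$, with $L_2$, for a subclass that contains no Rademacher sums.

### New results

**Theorem 1.** *If $X$ is of type $\mathscr L$, then $p\mapsto\|X\|_p/\gamma_p$ is nonincreasing on $[2,\infty)$. It is strictly decreasing unless $X$ is Gaussian or zero. In particular,*
$$C_{p,q}=\gamma_p/\gamma_q\qquad\text{for all real }p>q\ge2 .$$

**Corollary 2.** *Let $p>q\ge2$ be real.*

1. *If $X_j$ are independent and of type $\mathscr L$, and $v_j$ are vectors in a Hilbert space, then every finite sum $Z=\sum X_jv_j$ satisfies $\|Z\|_p\le(\gamma_p/\gamma_q)\|Z\|_q$.*
2. *Let $\xi_j$ be independent and uniform on $S^{d-1}$, and let $G_d$ be standard Gaussian in $\mathbb R^d$. The best $L_p$–$L_q$ constant for the sums $\sum a_j\xi_j$ is $\|G_d\|_p/\|G_d\|_q$. The case $d=2$ is that of Steinhaus sums.*
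3. *If $\omega_j$ are the spins of a finite Ising ferromagnet in a nonnegative external field and $a_j\ge0$, then $Z=\sum a_j\omega_j$ satisfies $\|Z\|_p\le(\gamma_p/\gamma_q)\|Z\|_q$.*

**Theorem 3.**

1. *For $p>1$, we have $C_{p,1}=\gamma_p/\gamma_1$ if and only if $p\ge5$.*
2. *For $p\ge6$ and $0<q<p$, we have $C_{p,q}=\gamma_p/\gamma_q$ if and only if $q\ge1$.*

We do not determine the remaining constants with $q<2$.

### Method

We start from the idea of [5] that moments can be read from the Hadamard product. Even moments are its Taylor coefficients, to which Newton's inequalities apply. Other moments depend on the characteristic function along the whole real line, where it oscillates and may return to 1.

The main new estimate is Lemma 4(c): up to a scale $T$ fixed by the fourth moment, each zero that has been passed contributes a factor of at most $(t/T)^2$. Beyond that scale we use the first zero and the positivity of the law. This settles $2\le p\le4$. Differentiation preserves real-rootedness and shifts $p$ by 2, which gives all larger exponents. The proof of Theorem 1 uses no earlier sharp Khinchin inequality.

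Throughout, $\psi=\Gamma'/\Gamma$, and integrals without limits are over $(0,\infty)$.

## 2. Estimates from the Hadamard product

In Sections 2–4, $X$ is a non-Gaussian variable of type $\mathscr L$ with $\mathbb EX^2=1$. By Hadamard's theorem, in the form given in [7, Proposition 2] and used in [5],
$$M(z)=e^{bz^2/2}\prod_j(1+\alpha_jz^2/2),\qquad b\ge0,\quad \alpha_1\ge\alpha_2\ge\dots\ge0,\quad\sum_j\alpha_j<\infty. \tag{1}$$
Here $\alpha_1>0$ and $b+\sum\alpha_j=1$. With $W(x)=(1-x)e^x$, this gives
$$f(t):=\mathbb E\cos(\sqrt{2t}\,X)=e^{-t}\prod_jW(\alpha_jt),\qquad t\ge0 .$$
Put
$$\delta=\sum_j\alpha_j^2,\qquad\rho=\sqrt\delta,\qquad T=2/\delta,\qquad t_1=1/\alpha_1 .$$
Comparing coefficients of $t^2$ gives $\delta=1-\mathbb EX^4/3$. Also $\delta\le\alpha_1\le\rho$. Hence
$$0<\delta\le\tfrac23,\qquad T\ge3,\qquad 1/\rho\le t_1\le T/2,\qquad f(t_1)=0 .$$

**Lemma 4.**

(a) *For $0\le t\le t_1$, we have $f(t)\le(1-\delta t)^{1/\delta}$.*

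(b) *For $0\le t\le1/\rho$, we have $f(t)\ge e^{-t}W(\rho t)$.*

(c) *For $0<t\le T$, we have $|f(t)|\le(t/T)^{2n(t)}$, where $n(t)=\#\{j:\alpha_jt>1\}$.*

*Proof.* For $t<t_1$,
$$\log f(t)=-t-\sum_{k\ge2}\frac{t^k}{k}\sum_j\alpha_j^k .$$
For $k\ge2$ we have $\delta^{k-1}\le\sum_j\alpha_j^k\le\rho^k$. The left inequality is Jensen's inequality for the probability measure with mass $b$ at $0$ and mass $\alpha_j$ at $\alpha_j$. The right one is the monotonicity of $\ell_k$ norms. These give (a) and (b).

For (c), put $y=t/T$ and $x_j=\alpha_jt$. Then $t=\sum x_j^2/(2y)$, so
$$|f(t)|=\prod_j|W(x_j)|\,e^{-x_j^2/(2y)} .$$
Factors with $x_j\le1$ are at most 1. It therefore suffices to prove
$$(x-1)e^x\le y^2e^{x^2/(2y)}\qquad(x>1,\ 0<y\le1).$$
As a function of $y$, the right side decreases until $y=x^2/4$ and then increases.

If $x\le2$, its minimum is $e^2x^4/16$. The function $(x-1)e^xx^{-4}$ has logarithmic derivative $(x-2)^2/(x(x-1))\ge0$ and equals $e^2/16$ at $x=2$, which proves this case.

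If $x\ge2$, the minimum over $(0,1]$ is $e^{x^2/2}$, and $(x-1)e^x\le e^{2x-2}\le e^{x^2/2}$. ∎

If $f(t)<0$, then $n(t)\ge1$. If $t>t_1$ and $f(t)>0$, then $n(t)\ge2$, and so $t>2$ because $\alpha_2\le1/2$. Since $|f|\le1$, we obtain
$$f(t)\ge-\min\{1,(t/T)^2\}\qquad(t\ge0), \tag{2}$$
$$f(t)\le\min\{1,(t/T)^4\}\,\mathbf 1_{\{t>2\}}\qquad(t\ge t_1). \tag{3}$$

## 3. Comparison with the Gaussian

Define
$$w(t)=T\,\frac{e^{-t}-f(t)}{t^2}.$$
This function is bounded, tends to 1 at the origin, and is $O(t^{-2})$ at infinity. We compare it with $e^{-t}$ from both sides.

### An upper bound

Writing $x=\rho t$, set
$$h(t)=\begin{cases}\big(\tfrac23x+\tfrac13x^2\big)e^{-t},&x\le1,\\[2pt] (2x^{-2}-1)_+\,e^{-t}+\min\{1/T,\;T/t^2\},&x>1.\end{cases}$$
Also put $\ell(t)=(1-e^{-t})/t$, with $\ell(0)=1$.

**Lemma 5.** *We have $w(t)\le e^{-t}+h(t)$ and $\int h<2.41$. For every $R\ge0$,*
$$H(R):=\int_R^\infty h(t)\,\frac{dt}t\le0.975\,\ell(R). \tag{4}$$

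*Proof.* Note that $T/t^2=2/x^2$. The series $2(1-W(x))/x^2=1+\frac23x+\cdots$ has nonnegative coefficients with sum 2. It is therefore at most $1+\frac23x+\frac13x^2$ on $[0,1]$. The bound on $w$ now follows from Lemma 4(b) when $x\le1$, and from (2) when $x>1$.

In both ranges, the term of $h$ containing $e^{-t}$ is at most $\rho te^{-t}$. The other term has integral $2-\rho/2$. Hence $\int h\le2+\rho/2<2.41$.

For (4), put $R_0=\sqrt{3/2}$, so that $1/\rho\ge R_0$, and put
$$c=\int_1^{\sqrt2}(2x^{-2}-1)\frac{dx}x=\frac{1-\log2}2 .$$

Suppose first that $R\ge1/\rho$. The minimum in the definition of $h$ contributes $T^{-1}(\log(T/R)+\frac12)$ to $H(R)$ if $R\le T$, and $T/(2R^2)$ if $R\ge T$. In either case this is at most $e^{-1/2}/R$. So $H(R)\le ce^{-R}+e^{-1/2}/R$. Moreover,
$$\frac{ce^{-R}+e^{-1/2}/R}{\ell(R)}=\frac{cRe^{-R}+e^{-1/2}}{1-e^{-R}}<0.94\qquad(R\ge R_0), \tag{5}$$
because the quotient decreases for $R\ge1$ and equals $0.937\ldots$ at $R_0$.

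Now suppose that $R\le1/\rho$. Then
$$H(R)\le\bar H(\rho,R):=\int_R^{1/\rho}\Big(\frac{2\rho}3+\frac{\rho^2t}3\Big)e^{-t}dt+ce^{-1/\rho}+\frac{\rho^2}2\Big(\log\frac2\rho+\frac12\Big).$$
Discarding nonnegative terms in the derivative gives
$$\partial_\rho\bar H\ge\rho\log(2/\rho)-\rho^{-1}e^{-1/\rho}\ge\rho\,(\log2-4e^{-2})>0 .$$
We may therefore increase $\rho$ to $\min\{1/R,1/R_0\}$.

If $R\ge R_0$, then $\bar H(1/R,R)\le ce^{-R}+e^{-1/2}/R$ as before, and (5) applies.

If $R\le R_0$, then
$$\frac d{dR}\Big[\bar H(1/R_0,R)-0.975\,\ell(R)\Big]=-e^{-R}\Big[\frac2{3R_0}+\frac{2R}9-0.975\,\frac{e^R-1-R}{R^2}\Big].$$
The last bracket is concave in $R$. It exceeds $0.54-0.5$ at $0$ and $0.81-0.79$ at $R_0$, so it is positive on $[0,R_0]$. It remains to check $R=0$:
$$\begin{aligned}\bar H(1/R_0,0)&=\frac{2(1-e^{-R_0})}{3R_0}+\frac29\big(1-(1+R_0)e^{-R_0}\big)+ce^{-R_0}+\frac{1+\log6}6\\&<0.385+0.077+0.046+0.466<0.975.\qquad∎\end{aligned}$$

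### An integrated lower bound

**Lemma 6.** *For $V\ge\sqrt3$, $0\le\eta\le1$ and $x\ge0$,*
$$\int_1^V(1-\cos ux)\,\frac{2\,du}{u^3}\ge\Big(\frac13-\frac1{V^2}\Big)(1-\cos\eta x).$$

*Proof.* If $x\le2$ and $1\le u\le\sqrt3$, then $x\le ux\le2\pi-x$. Hence $1-\cos ux\ge1-\cos x\ge1-\cos\eta x$, and the integral is at least $\frac23(1-\cos\eta x)$.

For $x\ge2$ it suffices to show that
$$I(x):=\int_1^\infty2u^{-3}\cos ux\,du\le\tfrac13 ,$$
since the integral in the lemma is then at least $\frac23-2V^{-2}$. Moving the contour to $1+i[0,\infty)$ gives $\big|\int_1^\infty u^{-3}e^{iux}du\big|\le1/x$. This settles $x\ge6$.

On $[2,6]$ consider
$$Q(x)=\frac{I(x)-1/3}{x^2}=2\int_x^\infty\frac{\cos u-1/3}{u^3}\,du .$$
By the sign of its derivative, $Q$ is largest at $x_*=2\pi-\arccos\frac13\in(5,5.06)$. Two integrations by parts give $I(x)=\cos x-x\sin x+x^2\operatorname{Ci}(x)$, where $\operatorname{Ci}$ is the cosine integral. The values
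$$\cos5=0.28366\ldots,\qquad\sin5=-0.95892\ldots,\qquad\operatorname{Ci}(5)=-0.19002\ldots$$
give $I(5)<0.328$, and so $Q(5)<-2\cdot10^{-4}$. On $[5,x_*]$ we have $\frac13-\cos u<0.05$. Thus
$$Q(x_*)\le Q(5)+2\cdot0.06\cdot0.05/125<0.\qquad∎$$

Define
$$v(t)=\frac{t^2}{T^3}\mathbf 1_{(2,T]}(t)+\frac T{t^2}\mathbf 1_{(T,3T]}(t).$$
Then $\int v\le\frac13+\frac23=1$.

**Lemma 7.** *For every $R>0$, we have $\int_0^Rw\,dt\ge\int_0^R(e^{-t}-v)\,dt$.*

*Proof.* Write $f=f_0+f_1$, where $f_0=f\mathbf 1_{[0,t_1]}$. It suffices to prove
$$T\int_0^R\frac{e^{-t}-f_0}{t^2}\,dt\ge\int_0^Re^{-t}dt,\qquad\quad T\int_0^R\frac{f_1}{t^2}\,dt\le\int_0^Rv\,dt. \tag{6}$$

*First inequality.* By Lemma 4(a), $f_0\le B$, where $B(t)=(1-\delta t)_+^{1/\delta}$. We have
$$D(t):=T\,\frac{e^{-t}-B(t)}{t^2}-e^{-t}=\frac{Te^{-t}}{t^2}\Big(1-e^tB(t)-\frac{\delta t^2}2\Big).$$
The last factor vanishes at 0 and has derivative
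$$\delta t\big(e^t(1-\delta t)_+^{1/\delta-1}-1\big).$$
This derivative is first positive and then negative. Indeed, $t+(1/\delta-1)\log(1-\delta t)$ is concave, vanishes at 0 with slope $\delta$, and tends to $-\infty$ at $1/\delta$. Hence $D$ is also first positive and then negative. So $\int_0^RD\ge0$ for all $R$ provided that $\int_0^\infty D\ge0$.

Put $N=1/\delta$. The beta integral and analytic continuation give
$$\int(e^{-t}-B(t))\,t^{z-1}dt=\Gamma(z)\Big(1-\frac{N^z\Gamma(N+1)}{\Gamma(N+1+z)}\Big),\qquad\operatorname{Re}z>-2 .$$
Letting $z\to-1$ and using the standard bound $\psi(N)<\log N-\frac1{2N}$, we get
$$\int\frac{e^{-t}-B(t)}{t^2}\,dt=\log N-\psi(N)>\frac1T .$$
Thus $\int D>0$.

*Second inequality.* For $R\le3T$ it follows from (3). For $R>3T$, use (3) on $[0,T]$. It remains to show that $T\int_T^Rf(t)t^{-2}dt\le\frac23$.

Apply Lemma 6 with $V=\sqrt{R/T}$, $\eta=\sqrt{t_1/T}$ and $x=\sqrt{2T}\,|X|$. Taking expectations and substituting $t=Tu^2$ gives
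$$T\int_T^R\frac{1-f(t)}{t^2}\,dt\ge\Big(\frac13-\frac TR\Big)(1-f(t_1))=\frac13-\frac TR .$$
Since $T\int_T^Rt^{-2}dt=1-T/R$, this is the required bound. ∎

## 4. Between the second and fourth moments

Put $r(s)=r_X(s)=\mathbb E|X|^{2s}/\mathbb E|G|^{2s}$.

**Proposition 8.** *The function $(1-r(s))/s$ has a strictly positive derivative on $(1,2)$.*

*Proof.* We use the standard Fourier representation of moments, as in [4]. For $1<s<2$, scaling shows that
$$\int\big(\cos(\sqrt{2t}\,x)-1+tx^2\big)t^{-s-1}dt$$
is a constant multiple of $|x|^{2s}$. The integrand is nonnegative. Taking expectations for $X$ and for $G$ gives
$$r(s)=\frac1{\Gamma(-s)}\int(f(t)-1+t)\,t^{-s-1}dt .$$
Write $s=1+\sigma$ and $\kappa=\kappa(\sigma)=\sigma/\Gamma(1-\sigma)$. Subtracting this formula from its Gaussian case yields
$$T\,\frac{1-r(s)}s=\kappa\int w(t)t^{-\sigma}dt .$$
We may differentiate under the integral. We must then show that $\int wK>0$, where
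$$K(t)=\partial_\sigma(\kappa t^{-\sigma})=\kappa t^{-\sigma}\log\frac\tau t,\qquad\log\tau=\frac{\kappa'}\kappa=\frac1\sigma+\psi(1-\sigma).$$

Differentiating the identities $\kappa\int e^{-t}t^{-\sigma}dt=\sigma$ and $\kappa\int\ell(t)t^{-\sigma}dt=1$ gives
$$\int e^{-t}K=1,\qquad\int\ell K=0. \tag{7}$$

Split $K=K_+-K_-$ into its positive and negative parts. The function $K_+$ is integrable, nonincreasing and supported in $(0,\tau]$. Applying Lemma 7 to its level sets gives $\int wK_+\ge\int(e^{-t}-v)K_+$. Lemma 5 gives $\int wK_-\le\int(e^{-t}+h)K_-$. By (7),
$$\int wK\ge1-\mathcal E,\qquad\text{where }\ \mathcal E=\int vK_++\int hK_- .$$

We show that $\mathcal E<1$. Direct computation gives, for $k\ge0$,
$$\max K_-=\frac{\tau^{-\sigma}}{e\,\Gamma(1-\sigma)},\qquad\int t^kK_+=\frac{\kappa\,\tau^{k+1-\sigma}}{(k+1-\sigma)^2},\qquad\int\frac{K_-}{t^2}=\frac{\kappa\,\tau^{-1-\sigma}}{(1+\sigma)^2}. \tag{8}$$
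Since $\Gamma(1-\sigma)\ge1$ and $\Gamma(2-\sigma)>0.88$, we also have
$$\kappa\le\sigma,\qquad\kappa\le\sigma(1-\sigma)/0.88. \tag{9}$$

**Case 1: $\tau\ge T$.** On the support of $K_-$ we have $h=T/t^2$. So (8) gives $\int hK_-\le\kappa\tau^{-\sigma}\le2^{-\sigma}\kappa$. Since $v$ vanishes on $[0,2]$ and has mass at most 1,
$$\int vK_+\le K(2)=2^{-\sigma}(\kappa'-\kappa\log2).$$
Moreover $\psi(1-\sigma)\le\psi(1)<-\frac12$, so
$$\kappa'=\frac{1+\sigma\psi(1-\sigma)}{\Gamma(1-\sigma)}\le1-\frac\sigma2 .$$
Hence $\mathcal E\le2^{-\sigma}\big(1-\frac\sigma2+(1-\log2)\sigma\big)<1$.

**Case 2: $2<\tau<T$.** Here $\max K_-\le1/e$, so $\int hK_-\le2.41/e<0.89$. By (8) and (9),
$$\int vK_+\le T^{-3}\int t^2K_+\le\kappa/4<0.08 .$$
Thus $\mathcal E<0.97$.

**Case 3: $\frac13\le\tau\le2$.** Now $\int vK_+=0$. With $\gamma_{\mathrm E}$ denoting Euler's constant,
$$\log\Gamma(1-\sigma)=\gamma_{\mathrm E}\sigma+\sum_{k\ge2}\frac{\zeta(k)}k\sigma^k\ge0.57\sigma+0.82\sigma^2 .$$
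Since $\log3<1.1$, (8) gives
$$\max K_-\le\exp(-1+0.53\sigma-0.82\sigma^2)\le e^{-0.91}<0.41 .$$
Thus $\mathcal E<0.41\cdot2.41<1$.

**Case 4: $\tau<\frac13$.** Again $\int vK_+=0$. Put
$$h_*(t)=\ell(t)-e^{-t}=\int_0^1(e^{-ut}-e^{-t})\,du .$$
Then $0\le h_*(t)\le t/2$. Also $\ell'(t)=-h_*(t)/t$, so $\int_R^\infty h_*(t)\,dt/t=\ell(R)$.

The function $tK_-(t)$ is nonnegative and nondecreasing. Apply (4) to its level sets, and then use $\int h_*K=-1$, which follows from (7). This gives
$$\mathcal E\le0.975\int h_*K_-=0.975\Big(1+\int h_*K_+\Big).$$
We have $(2-\sigma)^2-8\sigma(1-\sigma)=(3\sigma-2)^2\ge0$. So (8) and (9) give
$$\int h_*K_+\le\frac{\kappa\tau^{2-\sigma}}{2(2-\sigma)^2}\le\frac1{2\cdot3\cdot8\cdot0.88}<0.025 .$$
Thus $\mathcal E<0.975\cdot1.025<1$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* For a nonzero $X$ of type $\mathscr L$, let
$$u_X(s)=\frac{\log r_X(s)}s=2\log\frac{\|X\|_{2s}}{\gamma_{2s}} .$$
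Rescaling $X$ adds a constant to $u_X$, and $u_X$ is constant when $X$ is Gaussian. We prove by induction on $k\ge2$ that $u_X$ is strictly decreasing on $[1,k]$ for every nonzero non-Gaussian $X$ of type $\mathscr L$. We may assume that $\mathbb EX^2=1$.

On $(1,2)$, Proposition 8 gives $sr'<r-1\le r\log r$. This says that $u_X'<0$, which proves the case $k=2$.

For the induction step we use the zero-bias transform [3]. Let $X^*=UY$, where $U$ is uniform on $[-1,1]$ and $Y$ is independent of $U$ with law $x^2\,\mathbb P(X\in dx)$. Then
$$\mathbb Ee^{zX^*}=\frac{\mathbb E[X\sinh zX]}z=\frac{M'(z)}z .$$
This function is even, and it satisfies the growth condition by Cauchy's estimate. If $\pm i\beta_j$ are the zeros of $M$, then (1) gives
$$\frac{M'(z)}{M(z)}=bz+\sum_j\Big(\frac1{z-i\beta_j}+\frac1{z+i\beta_j}\Big).$$
The right side has positive real part when $\operatorname{Re}z>0$. So $M'$ has only imaginary zeros, and $X^*$ is of type $\mathscr L$.

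We have $\mathbb E|X^*|^{2s}=\mathbb E|X|^{2s+2}/(2s+1)$ and $\mathbb E|G|^{2s}=\mathbb E|G|^{2s+2}/(2s+1)$. Hence $r_{X^*}(s)=r_X(s+1)$, that is,
$$u_X(s+1)=\frac s{s+1}\,u_{X^*}(s). \tag{10}$$
By the induction hypothesis, $u_{X^*}$ is nonincreasing on $[1,k]$. It is negative there, because $u_{X^*}(1)=\log(1-\delta)<0$. The right side of (10) is therefore strictly decreasing on $[1,k]$. So $u_X$ is strictly decreasing on $[2,k+1]$, which completes the induction. ∎

*Proof of Corollary 2.* The reductions in parts 1 and 3 are those used in [5].

(1) We may assume that the space is real and finite-dimensional. Let $g$ be an independent standard Gaussian vector in it. For fixed $g$, the variable $F=\langle g,Z\rangle$ is of type $\mathscr L$. By Theorem 1 and Minkowski's integral inequality,
$$\gamma_p\|Z\|_p=\|F\|_p\le\frac{\gamma_p}{\gamma_q}\big\|\|F\|_{L_q(Z)}\big\|_{L_p(g)}\le\frac{\gamma_p}{\gamma_q}\big\|\|F\|_{L_p(g)}\big\|_{L_q(Z)}=\frac{\gamma_p}{\gamma_q}\,\gamma_p\|Z\|_q .$$

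(2) The characteristic function of a coordinate of $\xi_j$ is a multiple of $z^{1-d/2}J_{d/2-1}(z)$, which has only real zeros. So the first coordinate $Z_1$ of $Z=\sum a_j\xi_j$ is of type $\mathscr L$. By rotational invariance, $\|Z\|_p/\|G_d\|_p=\|Z_1\|_p/\gamma_p$, and Theorem 1 applies. Sharpness follows from the central limit theorem.

(3) Let $\varepsilon$ be an independent sign. Then $(\varepsilon,\varepsilon\omega_1,\varepsilon\omega_2,\dots)$ is an Ising ferromagnet in zero field. By the Lee–Yang theorem [6], $\varepsilon Z$ is of type $\mathscr L$, and it has the same absolute moments as $Z$. ∎

## 6. Exponents below two

In this section $S=\sum a_j\varepsilon_j$ with $a_j>0$ and $\sum a_j^2=1$, and $A=\sum a_j^4$. For $0<q<2$ we use the formula
$$|x|^q=c_q\int(1-\cos zx)\,z^{-q-1}dz,\qquad c_q>0,\quad c_1=2/\pi. \tag{11}$$

**Lemma 9.** *For $1\le q<2$, we have $\|S\|_q\ge\gamma_qe^{-A/4}$.*

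*Proof.* We follow Haagerup's method. Let $m\ge1$ and $\beta=me^{-1/(2m)}$, so that $m-\frac12\le\beta\le m$. Put
$$\Psi(R)=\int_0^R\big(e^{-\beta z^2/2}-|\cos z|^m\big)z^{-2}dz .$$
We claim that $\Psi(R)\ge0$ for all $R\in[0,\infty]$.

Haagerup [4] proved that
$$\frac2\pi\int\frac{1-|\cos z|^m}{z^2}\,dz=\frac{2\,\Gamma(\frac{m+1}2)}{\sqrt\pi\,\Gamma(\frac m2)} .$$
The right side is at least $\gamma_1\sqrt\beta$, by the classical formula
$$\log\frac{\Gamma(x+\frac12)}{\sqrt x\,\Gamma(x)}=-\int e^{-xu}\,\frac{\tanh(u/4)}{2u}\,du\ge-\frac1{8x}.$$
Comparing with (11) for $\sqrt\beta\,G$ gives $\Psi(\infty)\ge0$.

For $R\le\pi/2$, the claim follows from $\cos z\le e^{-z^2/2}$.

Let $R\ge\pi/2$. Rotating the contour gives $\big|\int_R^\infty e^{2iz}z^{-2}dz\big|\le1/(2R^2)$. By Jensen's inequality,
$$R\int_R^\infty\frac{|\cos z|^m}{z^2}dz\ge\Big(R\int_R^\infty\frac{\cos^2z}{z^2}dz\Big)^m\ge\Big(\frac12-\frac1{4R}\Big)^m>3^{-m}.$$
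On the other hand, $-(e^{-\beta z^2/2}/z)'=(1+\beta z^2)e^{-\beta z^2/2}z^{-2}$, so
$$R\int_R^\infty\frac{e^{-\beta z^2/2}}{z^2}dz\le\frac{e^{-\beta R^2/2}}{1+\beta R^2}\le\frac{e^{\pi^2/16}}{1+\pi^2/8}\,e^{-m\pi^2/8}<3^{-m}.$$
Hence $\Psi(R)\ge\Psi(\infty)\ge0$, which proves the claim.

Since $z^{1-q}$ is nonincreasing, the claim implies
$$c_q\int(1-|\cos z|^m)z^{-q-1}dz\ge\gamma_q^q\beta^{q/2}.$$
The weighted AM–GM inequality gives $\prod\cos a_jz\le\sum a_j^2|\cos a_jz|^{1/a_j^2}$. Applying (11), then the last display with $m=a_j^{-2}$, and then Jensen's inequality, we get
$$\mathbb E|S|^q\ge\gamma_q^q\sum a_j^2e^{-qa_j^2/4}\ge\gamma_q^qe^{-qA/4}.\qquad∎$$

The next lemma carries the $L_1$–$L_3$ comparison of [10] one step further.

**Lemma 10.** *If $\max a_j^2\le4/5$, then $\mathbb E|S|^5\le8(1-A)\,\mathbb E|S|$.*

*Proof.* Let $Z_j=S-a_j\varepsilon_j$, and let $U$ be independent and uniform on $[-1,1]$. We use the following identity from [1]:
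$$\mathbb E|S|^p=(p-1)\sum_j a_j^2\,\mathbb E|Z_j+a_jU|^{p-2},\qquad p\ge2. \tag{12}$$
It follows from $\mathbb E[\varepsilon_j\varphi(S)]=a_j\mathbb E\varphi'(Z_j+a_jU)$ with $\varphi(x)=x|x|^{p-2}$.

Put $d(z)=\frac12(1-z^2)_+$. Direct integration gives
$$\mathbb E|z+U|=\mathbb E|z+\varepsilon|-d(z),$$
$$\mathbb E|z+U|^3=\mathbb E|z+\varepsilon|^3-2\,\mathbb E|z+\varepsilon|+\tfrac12(5-z^2)\,d(z).$$
Let $d_j=a_j\mathbb E\,d(Z_j/a_j)\ge0$. Then (12) yields
$$\mathbb E|S|^3=2\,\mathbb E|S|-2\sum a_j^2d_j,\qquad\mathbb E|S|^5\le4\,\mathbb E|S|^3-8A\,\mathbb E|S|+10\sum a_j^4d_j .$$
Hence $\mathbb E|S|^5\le8(1-A)\mathbb E|S|-\sum a_j^2(8-10a_j^2)d_j$, and the last sum is nonnegative. ∎

Below, $S_n=n^{-1/2}(\varepsilon_1+\dots+\varepsilon_n)$.

*Proof of Theorem 3(1).* We first show that $\|S\|_5/\gamma_5\le\|S\|_1/\gamma_1$.

If $\max a_j^2>4/5$, then $\|S\|_1\ge\max a_j>\gamma_1$, while $\|S\|_5\le\gamma_5$. Otherwise, since $\gamma_5^5=8\gamma_1$, Lemmas 10 and 9 give
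$$\Big(\frac{\|S\|_5}{\gamma_5}\Big)^5\le e^{-A}\,\frac{\|S\|_1}{\gamma_1}\le\Big(\frac{\|S\|_1}{\gamma_1}\Big)^5 .$$
Theorem 1 now gives $C_{p,1}=\gamma_p/\gamma_1$ for all $p\ge5$.

For the converse, first let $4<p<5$ and $\varphi(x)=|x|^p$. Then $\varphi^{(4)}$ is $(p-4)$-Hölder. Replace the signs in $S_n$ by Gaussians one at a time, and expand to fourth order. Each remainder is $O(n^{-p/2})$, and the sum of the other $n-1$ terms converges in law to $G$, uniformly over the steps. Therefore
$$\mathbb E\varphi(S_n)=\mathbb E\varphi(G)-\frac{\mathbb E\varphi^{(4)}(G)}{12n}+o(1/n),\qquad\mathbb E\varphi^{(4)}(G)=p(p-2)\gamma_p^p .$$
For even $n$, Stirling's formula gives
$$\|S_n\|_1=\sqrt n\binom n{n/2}2^{-n}=\gamma_1\Big(1-\frac1{4n}+O(n^{-2})\Big).$$
Thus, for large even $n$,
$$\frac{\|S_n\|_p}{\|S_n\|_1}=\frac{\gamma_p}{\gamma_1}\Big(1+\frac{5-p}{12n}+o(1/n)\Big)>\frac{\gamma_p}{\gamma_1}.$$
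By Theorem 1, the same sums show that $C_{p,1}>\gamma_p/\gamma_1$ for $2\le p\le4$. Finally, for $1<p<2$,
$$\frac{\mathbb E|S_2|^p}{\gamma_p^p}=\frac{\sqrt\pi}{2\,\Gamma(\frac{p+1}2)}>\Big(\frac{\sqrt\pi}2\Big)^p=\Big(\frac{\|S_2\|_1}{\gamma_1}\Big)^p.\qquad∎$$

*Proof of Theorem 3(2).* The case $q\ge2$ is Theorem 1.

Let $1\le q<2$. We have $\mathbb ES^6=15-30A+16\sum a_j^6$ and $\sum a_j^6\le A^{3/2}$. The AM–GM inequality gives $\frac{16}{15}A^{3/2}\le\frac12A+\frac58A^2$. Since $A\le1$,
$$\frac{\mathbb ES^6}{\gamma_6^6}\le1-\frac32A+\frac58A^2\le\Big(1-\frac A2\Big)^3\le e^{-3A/2}.$$
By Theorem 1 and Lemma 9,
$$\frac{\|S\|_p}{\gamma_p}\le\frac{\|S\|_6}{\gamma_6}\le e^{-A/4}\le\frac{\|S\|_q}{\gamma_q}.$$

Now let $0<q<1$, and let $n$ be even and large. By (11),
$$\gamma_q^q-\mathbb E|S_n|^q=c_q\int\big(\cos^n(z/\sqrt n)-e^{-z^2/2}\big)z^{-q-1}dz .$$
The bracket is everywhere at least $-z^4e^{-z^2/2}/n$. For $z\le\sqrt n$ this follows from $\log\cos u\ge-u^2/2-u^4$ on $[0,1]$. For $z>\sqrt n$ it follows from $\cos^n\ge0$.

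On the interval $|z-\pi\sqrt n|\le1$, the bracket is at least $1/4$. The integral is therefore at least $c\,n^{-(1+q)/2}-O(1/n)$ for some $c>0$. Since $(1+q)/2<1$, we get
$$\|S_n\|_q/\gamma_q\le1-c'n^{-(1+q)/2}\qquad\text{for some }c'>0 .$$
For a fixed even integer $k\ge p$, Theorem 1 gives
$$\|S_n\|_p/\gamma_p\ge\|S_n\|_k/\gamma_k=1-O(1/n).$$
Hence $C_{p,q}>\gamma_p/\gamma_q$. ∎
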